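\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\val}{\mathfrak{v}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
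\newtheorem{example}[theorem]{Example}
\newtheorem*{definitionA}{Definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Stable displaceability via complex cobordism]{Stable displaceability of compact sets and toric fibers via complex cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to Gromov's holomorphic disc argument. A compact subset of a closed symplectic manifold is displaceable after multiplication by the zero section of some $T^*T^d$ if and only if an Euler class vanishes in the complex cobordism of a space of perturbed holomorphic discs. As an application, we solve the displaceability problem for toric fibers in all dimensions up to stabilization, that is, up to repeating facets and multiplying by equators. All stabilizations of a fiber are non-displaceable exactly when its critical point equations can be solved in a formal group over a valued field. This gives a geometric characterization of the tropical locus of Kim and Lee. It also follows that powers of a stably non-displaceable set are stably non-displaceable, whereas a product of two such sets can be displaceable.
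\end{abstract}

\maketitle

\section{Introduction}

Deciding which subsets of a symplectic manifold can be moved off themselves by a Hamiltonian diffeomorphism is a basic problem of symplectic topology, and toric fibers are its standard test case. The two possible answers are established by unrelated methods. Non-displaceability is proved with holomorphic curves, following Gromov \cite{Gr}. This was done for toric fibers by Cho--Oh \cite{CO}, Fukaya--Oh--Ohta--Ono \cite{FOOO1,FOOO2} and Woodward \cite{W}. For general compact sets one has the heavy sets of Entov--Polterovich \cite{EP}, which Mak--Sun--Varolgunes \cite{MSV} characterized by relative symplectic cohomology. Displaceability is proved by special constructions, such as the probes of McDuff \cite{Mc} and Abreu--Borman--McDuff \cite{ABM}, or the almost toric fibrations used by Schmitz \cite{Schm} in dimension four.

Kim and Lee \cite{KL} showed that the fibers detected in \cite{FOOO1,FOOO2}, called \emph{strongly bulk-balanced}, are those over an explicit intersection of tropical hypersurfaces. Following \cite{FOOO2}, they asked whether all other fibers are displaceable. Behind this lies a general question: if holomorphic curves do not obstruct a displacement, does one exist? Taken literally this fails, as one sees from a contractible circle enclosing more than half the area of a torus. The usual remedy is to stabilize.

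\begin{definitionA}
A compact set $K\subset X$ is \emph{stably displaceable} if, for some $d\ge0$, the product of $K$ with the zero section is displaceable in $X\times T^*T^d$ by a compactly supported Hamiltonian diffeomorphism.
\end{definitionA}

In \cite{EP} one takes $d=1$. We allow every $d$; compare \cite{Ka}. We show that with this definition the general question has a positive answer.

Fix a compatible almost complex structure $J$ on $X$. Let $E$ be a finite-dimensional vector space parametrizing inhomogeneous terms $\nu_e$ for the Cauchy--Riemann equation on the disc. Let $\cM_E$ be the space of pairs $(e,w)$, where $w$ is a disc with boundary in $K$ and
\[
\bar\partial_Jw=\nu_e(w),\qquad \int w^*\omega\le0 .
\]
In the $L^2$ topology the projection $\cM_E\to E$ is proper. Pulling back the Thom class of $E$ gives a compactly supported complex cobordism class $\theta_E(K)\in MU_c^{\dim E}(\cM_E)$. The precise definition is in Section~\ref{sec:strips}. It uses no transversality, and $K$ is an arbitrary compact set. Here is our main result.

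\begin{thmx}[Theorem~\ref{thm:A}]\label{A}
Let $K$ be a compact subset of a closed symplectic manifold $X$. The following are equivalent:
\begin{enumerate}
\item $K$ is stably displaceable.
\item $\theta_E(K)=0$ for some $E$.
\item Some power $K^k\subset X^k$, $k\ge1$, is stably displaceable.
\end{enumerate}
\end{thmx}

The implication from (1) to (2) is a form of Gromov's argument \cite{Gr,Oh}. Classes of this kind go back to Hofer \cite{Ho} and, in gauge theory, to Bauer--Furuta \cite{BF}. The content of the theorem is the converse. The nilpotence theorem \cite{DHS} turns the vanishing of $\theta_E(K)$ into a nonlocal perturbation of the Cauchy--Riemann equation all of whose solutions have positive area. Convex duality then produces a Lyapunov function on path space, and this function generates the displacement. The duality is modelled on Sullivan's theory of cycles \cite{Su}. Lyapunov functions in finite dimensions were used to displace submanifolds by Laudenbach--Sikorav \cite{LS}, and nonlocal action functionals were studied by Albers--Frauenfelder--Schlenk \cite{AFS}.

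Now let $X$ be the compact toric manifold with moment polytope
\[
P=\{\bu\in M_\R: l_j(\bu)=\langle\bu,\bv_j\rangle-\lambda_j\ge0,\ 1\le j\le m\},
\]
and let $L(\bu)$ be the fiber over an interior point.

\begin{definitionA}
The fiber $L(\bu)$ is \emph{formally balanced} if there are a field $\Bbbk$, complete for a real valuation $\val$, a one-dimensional commutative formal group law $F$ over its valuation ring, and $z_1,\dots,z_m\in\Bbbk$ such that $\val(z_j)=l_j(\bu)$ and
\begin{equation}\label{eq:bal}
[\langle\bm,\bv_1\rangle]_F(z_1)+_F\dots+_F[\langle\bm,\bv_m\rangle]_F(z_m)=0\qquad\text{for all }\bm\in M.
\end{equation}
\end{definitionA}

The additive law over the complex Novikov field gives exactly the strongly bulk-balanced fibers (Lemma~\ref{lem:additive}). That other coefficients carry further information is familiar in Floer theory; see for instance \cite{AB,EL}.

The manifold $X$ is a reduction of $\C^m$ by a torus. Repeating each coordinate $r$ times gives a compact toric manifold $X^{[r]}$ with a fiber $L(\bu)^{[r]}$; this is the wedge construction of toric topology \cite{BBCG}. A \emph{stabilization} of $L(\bu)$ is a product of some $L(\bu)^{[r]}$ with finitely many equators in two-spheres of arbitrary areas. It is again a fiber of a compact toric manifold.

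\begin{thmx}[Theorem~\ref{thm:B}]\label{B}
For a fiber $L(\bu)$ of a compact toric manifold, the following are equivalent:
\begin{enumerate}
\item $L(\bu)$ is formally balanced.
\item $L(\bu)^{[r]}$ is stably non-displaceable for every $r\ge1$.
\item Every stabilization of $L(\bu)$ is non-displaceable.
\end{enumerate}
If these conditions fail, then $L(\bu)^{[r]}$ is stably displaceable for all large $r$.
\end{thmx}

For the non-displaceability we work equivariantly in $\C^m$, as in Givental \cite{Gi} and Woodward \cite{W}. Again the main point is the converse. It shows that no obstruction which survives stabilization can detect any further fiber. It also identifies a sense in which the question of Kim and Lee has a positive answer in every dimension.

\begin{corx}\label{C}
A toric fiber $L$ is strongly bulk-balanced if and only if, for every strongly bulk-balanced toric fiber $L'$, all stabilizations of $L\times L'$ are non-displaceable.
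\end{corx}

Over a fixed ground field, products of heavy sets are heavy \cite{EP}. By Theorem~\ref{A}, stable non-displaceability is inherited by powers. It is not inherited by products.

\begin{corx}\label{D}
There are two stably non-displaceable toric fibers whose product is displaceable.
\end{corx}

Two limitations should be stated. We do not bound the number $d$ of stabilizing factors, so we construct no displacements inside $X$ itself. Also, although Theorem~\ref{A} applies to every toric fiber, we deduce the vanishing of $\theta_E$ from \eqref{eq:bal} only for large $r$, where no spheres bubble off in the relevant range of areas. This leaves the following open.

\begin{question}
If $L(\bu)$ is not formally balanced, is $L(\bu)$ itself stably displaceable?
\end{question}

Section~\ref{sec:strips} defines the class $\theta_E(K)$ and states two theorems from the literature. Section~\ref{sec:formal} treats the algebra of formally balanced fibers. Section~\ref{sec:examples} gives examples and derives the two corollaries. Theorems~\ref{A} and~\ref{B} are proved in Sections~\ref{sec:A} and~\ref{sec:B}.

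\section{Perturbed holomorphic strips}\label{sec:strips}

In this section we set up the spaces of solutions. Here and in Section~\ref{sec:A}, $(X,\omega)$ is closed, $J$ is compatible with $\omega$, and $K\subset X$ is compact. We embed $X$ isometrically in a Euclidean space. Our sign convention is $\omega(\cdot,X_H)=dH$.

\subsection{Solutions and compactness}

Let $Z=\R\times(0,1)$. For an open rectangle $\Omega\Subset Z$ put $\mathbb V_\Omega=L^2(\Omega,C^0(X,TX))$. A \emph{perturbation} is an element $\nu$ of some $\mathbb V_\Omega$, extended by zero. Those which are smooth on $Z\times X$ are dense in $\mathbb V_\Omega$.

A \emph{$\nu$-strip} on an interval $I$ is a map $w:I\times(0,1)\to X$ with $dw\in L^2$ whose traces on $I\times\{0,1\}$ lie in $K$ almost everywhere and which solves
\begin{equation}\label{eq:CR}
\partial_sw+J(w)\partial_tw=\nu(s,t,w).
\end{equation}
Unless stated otherwise, $I=\R$. Since $Z$ is biholomorphic to the open unit disc $\D$, a strip is then the same as a solution in $W^{1,2}(\D,X)$ with boundary values in $K$. Squaring \eqref{eq:CR} gives
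\begin{equation}\label{eq:energy}
\cA(w):=\int w^*\omega=\frac12\int|dw|^2-\frac12\int|\nu(s,t,w)|^2 .
\end{equation}

\begin{lemma}\label{lem:compact}
Let $\nu_i\to\nu$ in $\mathbb V_\Omega$. Let $w_i$ be $\nu_i$-strips on intervals exhausting $\R$, with areas bounded above. Then a subsequence converges in $L^2_{\rm loc}$ to a $\nu$-strip $w$ with $\cA(w)\le\liminf\cA(w_i)$.
\end{lemma}

\begin{proof}
We may assume that the areas converge. By \eqref{eq:energy} the energies are bounded. So on bounded parts of $Z$ a subsequence converges weakly in $W^{1,2}$, while the maps and their traces converge in $L^2$ and almost everywhere. Then $\nu_i(w_i)\to\nu(w)$ in $L^2$ and $J(w_i)\partial_tw_i\to J(w)\partial_tw$ weakly. Hence $w$ is a $\nu$-strip. The inequality follows from \eqref{eq:energy} and lower semicontinuity of the energy.
\end{proof}

The next lemma is the standard estimate of \cite{Gr,Oh}. We identify $T^*T^d$ with $\C^d/\Z^d$, so that the zero section is $\R^d/\Z^d$.

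\begin{lemma}\label{lem:gromov}
Let $X'$ be the product of a closed symplectic manifold with $\C^m\times T^*T^d$, with a product almost complex structure. Let $H$ be a compactly supported Hamiltonian which vanishes for $t$ near $0$ and $1$ and displaces a compact set $K'\subset X'$. For every $C\in\R$ there is $\beta\in C_c^\infty(\R)$ such that no $\beta(s)JX_H$-strip with boundary in $K'$ has area at most $C$.
\end{lemma}

\begin{proof}
Let $\beta$ equal $1$ on $[-R,R]$ and be monotone on either side. A strip of area at most $C$ satisfies
\[
\int|\partial_tw-\beta X_H|^2=\int\omega(\partial_sw,\partial_tw-\beta X_H)=\cA(w)+\int\beta'H(t,w)\le C+2\max|H|.
\]
If such strips exist for $R\to\infty$, suitable slices $w(s,\cdot)$ are paths $\gamma$ with ends in $K'$ and $\|\dot\gamma-X_H(\gamma)\|_{L^2}\to0$. They subconverge to a chord from $K'$ to $K'$, a contradiction.
\end{proof}

We also recall that $\bar\partial$ on the disc, with real boundary conditions, has a bounded real-linear right inverse $\mathsf S:L^2(\D,\C^d)\to W^{1,2}(\D,\C^d)$. Every map $\mathsf Sf$ has area zero, by Stokes' theorem. We use the same letter for the corresponding operator on $Z$.

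\subsection{The Euler class and feedbacks}

A \emph{$k$-fold parameter space} is a finite-dimensional real vector space $E$ with $k$ linear maps $e\mapsto\nu^1_e,\dots,\nu_e^k$ into the smooth perturbations. These maps need not be injective. Put
\[
\cM_E=\Big\{(e,w_1,\dots,w_k): w_i\text{ is a $\nu_e^i$-strip},\ \sum_i\cA(w_i)\le0\Big\}\subset E\times L^2_{\rm loc}(Z,X)^k .
\]
For bounded $e$ each area is bounded below by \eqref{eq:energy}, and hence also above. By Lemma~\ref{lem:compact}, $\cM_E$ is closed and its projection $p$ to $E$ is proper.

For compact metrizable spaces we use the cohomology theory represented by $MU$. It turns inverse limits of such spaces into direct limits, and it has Thom isomorphisms for complex vector bundles. By $MU^*_c$ we mean the reduced cohomology of the one-point compactification.

\begin{definition}
For a $1$-fold parameter space, $\theta_E(K)\in MU_c^{\dim E}(\cM_E)$ is the pullback under $p$ of a generator of $MU_c^{\dim E}(E)\cong\Z$.
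\end{definition}

\begin{definition}
A \emph{feedback} is a bounded continuous map $\Phi:\cM_E\to E$ with $\Phi(e,w)\ne e$ at every point. We say that $K$ satisfies $(F_k)$ if some $k$-fold parameter space admits a feedback.
\end{definition}

\subsection{Superposition and nilpotence}

We need the stationary case of the superposition principle of Ambrosio--Trevisan.

\begin{theorem}[Theorem 7.1 in \cite{AT}]\label{thm:AT}
Let $\mu$ be a Borel probability measure on $\R^\N$ and let $V$ be a Borel vector field whose components lie in $L^1(\mu)$. Suppose that $\int Vg\,d\mu=0$ for every smooth compactly supported function $g$ of the first $n$ coordinates, for all large $n$. Then for every $S>0$ there is a probability measure on curves $[0,S]\to\R^\N$ whose marginal at each time is $\mu$. It is concentrated on curves which are absolutely continuous in each coordinate and have velocity $V$ at almost every time.
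\end{theorem}

A map of spectra is \emph{$MU$-null} if its smash product with $MU$ is null. We use the nilpotence theorem in the following form, due to Hopkins--Smith.

\begin{theorem}[See Section 3 in \cite{Ma}, and Section 3.5 in \cite{Hop}]\label{thm:HS}
Let $\kappa>0$. For all large $n$ the following holds. If $Y$ is a finite spectrum with cells of dimension at most $n$, then every map $Y\to\Sph$ which is a composite of at least $\kappa n$ $MU$-null maps is null.
\end{theorem}

The cited statement is that the $n$-truncated sphere has nilpotence exponent $o(n)$. That is, if $I$ is the fiber of $\Sph_{(p)}\to BP$, then $I^{\wedge s}\to\tau_{\le n}\Sph_{(p)}$ is null for some $s=o(n)$. A composite of $s$ $MU$-null maps lifts $p$-locally to $I^{\wedge s}$, which gives the form above at each prime. As $I$ is $(2p-3)$-connective, only the finitely many primes with $\kappa(2p-3)\le1$ restrict $n$.

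\section{Formal groups and tropicalizations}\label{sec:formal}

This section compares formal balance with the criterion of \cite{KL} and expresses its failure as a relation in complex cobordism. We write $a_j=l_j(\bu)$ and $a\cdot\beta=\sum a_j\beta_j$.

\subsection{Toric fibers and their stabilizations}

The map $\bm\mapsto(\langle\bm,\bv_j\rangle)_j$ embeds $M\cong\Z^n$ as a direct summand of $\Z^m$. The quotient $\Z^m/M$ is the character group of a subtorus $G\subset T^m$. We normalize $\omega$ so that $X$ is the reduction of $\C^m$ by $G$ at the level containing
\[
T(a)=\{\xi\in\C^m:\pi|\xi_j|^2=a_j\text{ for all }j\}.
\]
Then $L(\bu)=T(a)/G$.

Let $G$ act diagonally on $(\C^m)^r$, with coordinates $\xi_{j,i}$ for $1\le i\le r$. We define $X^{[r]}$ as the reduction at the level containing $T(a)^r$, and put $L(\bu)^{[r]}=T(a)^r/G$. The level set consists of the points for which $(\frac\pi r\sum_i|\xi_{j,i}|^2)_j=(l_j(\bu'))_j$ for some $\bu'\in P$. It is compact and $G$ acts freely on it. So $X^{[r]}$ is a compact toric manifold, with one facet for each pair $(j,i)$. As a complex manifold it is $U/G_\C$. Here $U$ is the set of $\xi$ such that the facets $j$ of $P$ with $\xi_{j,1}=\dots=\xi_{j,r}=0$ have a common point.

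A solution of \eqref{eq:bal} is the same as a homomorphism from $\Z^m/M$ to the group $(\{\val>0\},+_F)$ which sends the $j$-th coordinate character to an element of valuation $a_j$. This description does not change when coordinates are repeated. A product of two fibers is formally balanced exactly when one pair $(\Bbbk,F)$ works for both. For an equator the equation is $z_1=z_2$, and any pair works after extending $\Bbbk$ so that its value group is $\R$. We obtain:

\begin{lemma}\label{lem:stab}
Every stabilization of a formally balanced fiber is formally balanced.
\end{lemma}

\subsection{The additive law}

By Theorem A of \cite{KL}, $L(\bu)$ is strongly bulk-balanced if and only if
\begin{equation}\label{eq:KL}
\min\{a_j:\langle\bm,\bv_j\rangle\ne0\}\text{ is attained at least twice, for every }\bm\in M\setminus\{0\}.
\end{equation}
Let $\Lambda$ be the Novikov field over $\C$, with parameter $T$.

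\begin{lemma}\label{lem:additive}
Condition \eqref{eq:KL} holds if and only if $\sum z_j\bv_j=0$ for some $z_j\in\Lambda$ with $\val(z_j)=a_j$.
\end{lemma}

\begin{proof}
A solution gives \eqref{eq:KL} by the ultrametric inequality. Conversely, \eqref{eq:KL} says that each $\bv_j$ lies in the rational span of the other $\bv_i$ with $a_i\le a_j$. Let $y^{(j)}\in\Q^m$ be the corresponding linear relation. Then $z=\sum_jc_jT^{a_j}y^{(j)}$ is a solution for generic $c_j\in\C$.
\end{proof}

\subsection{A relation in complex cobordism}

Let $z_j\in MU^2(BT^m)$ now denote the Euler class of the $j$-th coordinate character. Fix a basis of $M$, and let $\rho_1,\dots,\rho_n$ be the corresponding left sides of \eqref{eq:bal} for the universal formal group law. Since $M$ is a direct summand, the $\rho_i$ are part of a coordinate system in the graded power series ring $MU^*[[z_1,\dots,z_m]]$, and
\[
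MU^*(BG)=MU^*[[z_1,\dots,z_m]]/(\rho_1,\dots,\rho_n).
\]

\begin{lemma}\label{lem:certificate}
If $L(\bu)$ is not formally balanced, there is $\alpha\in\Z_{\ge0}^m$ such that
\begin{equation}\label{eq:cert}
z^\alpha\in\big(z^\beta: a\cdot\beta>a\cdot\alpha\big)\quad\text{in }MU^*(BG).
\end{equation}
\end{lemma}

\begin{proof}
The ring $S=MU^*(BG)$ is a domain. As $P$ is compact, every coordinate character is nontrivial on $G$, so $z_j\ne0$ in $S$. In the fraction field let $S'$ be the $S$-span of the $z^\gamma$ with $\gamma\in\Z^m$ and $a\cdot\gamma\ge0$. It is a ring, and the span $\mathfrak a$ of the $z^\gamma$ with $a\cdot\gamma>0$ is an ideal of $S'$. If $1\in\mathfrak a$, clearing denominators gives \eqref{eq:cert}.

Otherwise some valuation ring $\mathcal O\supset S'$ of the fraction field contains $\mathfrak a$ in its maximal ideal. Thus $z^\gamma\in\mathcal O$ exactly when $a\cdot\gamma\ge0$. The formula
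\[
\val(f)=\sup\{a_1i/k: i\ge0,\ k\ge1,\ f^k\in z_1^i\mathcal O\}
\]
defines a valuation $\mathcal O\to[0,\infty]$ with $\val(z_j)=a_j$. Let $\Bbbk$ be the completed fraction field of $\mathcal O/\val^{-1}(\infty)$. The map $MU^*\to\mathcal O$ gives a formal group law over the valuation ring of $\Bbbk$. The part of $\rho_i$ of degree less than $k$ in the $z_j$ lies in $(z_1,\dots,z_m)^kS$, so its valuation is at least $k\min a_j$. Letting $k\to\infty$ shows that the images of the $z_j$ solve \eqref{eq:bal}, contrary to the assumption.
\end{proof}

\section{Examples}\label{sec:examples}

Here we apply Theorem~\ref{B}. We also use its quantitative form, Proposition~\ref{prop:flex}: under \eqref{eq:cert}, the fiber $L(\bu)^{[r]}$ is stably displaceable once $(r-1)\min a_j>a\cdot\alpha$.

\begin{example}\label{ex:bundle}
For $d\ge1$ let $X_d$ be the $\C P^1$-bundle over $\C P^d$ whose polytope in $\R^{d+1}$ is given by
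\[
l_0=u_0,\quad l_\infty=4-u_0,\quad l_i=u_i\ \ (1\le i\le d),\quad l_{d+1}=1+du_0-u_1-\dots-u_d .
\]
For $1\le t<\frac{2d+1}{d+1}$ let $L_d(t)$ be the fiber with $a_1=\dots=a_{d+1}=t$. Then $a_0=t+\frac{t-1}d<2<a_\infty$. The equations \eqref{eq:bal} read
\begin{equation}\label{eq:bundle}
z_1=\dots=z_{d+1},\qquad z_0=z_\infty-_F[d]_F(z_1).
\end{equation}
Since $[d]_F(z_1)=dz_1+O(z_1^2)$ and $a_0<2t$, they force $\val(d)=(t-1)/d$. Conversely, the additive law gives a solution over any complete field with value group $\R$ in which $d$ has this valuation. So $L_d(1)$ is strongly bulk-balanced. For $t>1$ the fiber $L_2(t)$ is formally balanced over an extension of $\Q_2$, but it is not strongly bulk-balanced.
\end{example}

\begin{proof}[Proof of Corollary~\ref{C}]
If $L$ and $L'$ are strongly bulk-balanced, then $L\times L'$ is formally balanced by Lemma~\ref{lem:additive}, and Theorem~\ref{B} applies. If $L$ is not strongly bulk-balanced, then for some $\bm$ the minimum in \eqref{eq:KL} is attained at a single index $j$. Put $d=|\langle\bm,\bv_j\rangle|$ and $L'=L_d(1)$. A solution for $L\times L'$ would have $\val(d)=0$. The $j$-th term of \eqref{eq:bal} would then have valuation $a_j$ and all other terms larger valuation, which is impossible. By Theorem~\ref{B}, some stabilization of $L\times L'$ is displaceable.
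\end{proof}

\begin{example}\label{ex:product}
Consider $L_2(t)\times L_2(t')$ with $1\le t<t'<5/3$, and mark the variables of the second factor with primes. By \eqref{eq:bundle} we have $z_0+2z_1\in(z_1^2,z_\infty)$ in $MU^*(BG)$, and likewise for the second factor. Hence
\[
z_0z_1'\in\big(z_1z_0',\ z_1^2z_1',\ z_\infty z_1',\ z_1z_1'^2,\ z_1z_\infty'\big).
\]
This is a relation \eqref{eq:cert} with $a\cdot\alpha=t+t'+\frac{t-1}2<4$. All the $a_j$ are at least $1$, so $r=5$ suffices. Thus the single manifold $X_2^{[5]}$ contains an interval of stably non-displaceable fibers $L_2(t)^{[5]}$, and the product of any two distinct ones is stably displaceable.
\end{example}

\begin{proof}[Proof of Corollary~\ref{D}]
A bounded part of $T^*T^d$ embeds in a product of large spheres, with the zero section going to the product of the equators. So the product in Example~\ref{ex:product} becomes displaceable after multiplying its second factor by equators of large spheres. Both factors are stably non-displaceable by Lemma~\ref{lem:stab} and Theorem~\ref{B}.
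\end{proof}

\section{Proof of Theorem~\ref{A}}\label{sec:A}

We prove the main theorem with one more equivalent condition.

\begin{theorem}[Theorem~\ref{A}]\label{thm:A}
For a compact subset $K$ of a closed symplectic manifold, the following are equivalent:
\begin{enumerate}
\item $K$ is stably displaceable.
\item $\theta_E(K)=0$ for some $1$-fold parameter space $E$.
\item $K^k$ is stably displaceable for some $k\ge1$.
\item $K$ satisfies $(F_k)$ for some $k\ge1$.
\end{enumerate}
\end{theorem}

\subsection{Construction of feedbacks}

\begin{lemma}\label{lem:disp-to-F}
If $K^k$ is stably displaceable, then $K$ satisfies $(F_k)$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:gromov} gives a perturbation $\beta JX_H$ on $X^k\times T^*T^d$ for which no strip with boundary in $K^k\times T^d$ has area $\le0$. Let it be supported over $\Omega$, and write its components as $N^1,\dots,N^k,N^0$, the last one along $T^*T^d$. Put $\mathbb B=\mathbb V_\Omega^k\oplus L^2(\Omega,\C^d)$. For $v\in L^2(\Omega,\C^d)$ and $w=(w_1,\dots,w_k)$ define $\Psi(v,w)=(\hat\nu^1,\dots,\hat\nu^k,\hat v|_\Omega)\in\mathbb B$ by
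\[
\hat v=\mathsf S\big(N^0(w,v)\big),\qquad \hat\nu^i(x)=N^i(w_1,\dots,w_{i-1},x,w_{i+1},\dots,w_k,\hat v),
\]
where the arguments $(s,t)$ are suppressed. The map $\Psi$ is continuous for the $L^2$ topologies and bounded, say by $R_0$.

Call $(b,w)$ \emph{admissible} if $b=(\nu^1,\dots,\nu^k,v)\in\mathbb B$ has norm at most $R_0+1$, each $w_i$ is a $\nu^i$-strip, and $\sum\cA(w_i)\le0$. No admissible pair has $b=\Psi(v,w)$, for then $(w,\hat v)$ would be a strip of the excluded kind. On admissible pairs $w$ and $\hat v$ are bounded in $W^{1,2}(\Omega)$, so $\Psi$ takes its values in a compact set $\mathcal K\subset\mathbb B$. With Lemma~\ref{lem:compact} this gives $\varepsilon\in(0,1)$ such that $\|b-\Psi(v,w)\|\ge\varepsilon$ for all admissible pairs.

Choose a finite $\varepsilon$-net for $\mathcal K$ consisting of smooth elements, and let $E$ be its span. It is a $k$-fold parameter space. A partition of unity gives a continuous map $\Pi:\mathbb B\to E$, bounded by $R_0+1$, which moves each point of $\mathcal K$ by less than $\varepsilon$. A point of $\cM_E$ with $b=\Pi\Psi(v,w)$ would be admissible and violate the inequality above. So $\Pi\circ\Psi$ is a feedback.
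\end{proof}

\begin{lemma}\label{lem:Fk-F1}
Condition $(F_k)$ implies $(F_1)$, and $(F_1)$ implies that $\theta_E(K)=0$ for some $E$.
\end{lemma}

\begin{proof}
Extend a $k$-fold feedback $\Phi$ to a bounded continuous map on $E\times L^2_{\rm loc}(Z,X)^k$. Put
\[
\nu_e(s,\cdot)=\sum_{i=1}^k\nu_e^i(s-2iR,\cdot),\qquad \Phi_R(e,w)=\Phi\big(e,w(\cdot+2R),\dots,w(\cdot+2kR)\big).
\]
Suppose that for $R\to\infty$ there are $\nu_e$-strips of area $\le0$ with $e=\Phi_R(e,w)$. The parameters $e$ are bounded. The area density is nonnegative where $\nu_e$ vanishes, so the restrictions of $w$ to the $k$ intervals $[(2i-1)R,(2i+1)R]$ have total area $\le0$. By Lemma~\ref{lem:compact} their translates subconverge to a point of the original space $\cM_E$ at which $\Phi=e$. This is impossible, so $\Phi_R$ is a feedback for large $R$.

For a $1$-fold feedback, $p-s\Phi$ with $s\in[0,1]$ is a proper homotopy from $p$ to a map which misses $0$. Hence $\theta_E(K)=0$.
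\end{proof}

\begin{lemma}\label{lem:nilp}
If $\theta_E(K)=0$, then $K$ satisfies $(F_k)$ for all large $k$.
\end{lemma}

\begin{proof}
Let $E=\R^d$. By continuity of $MU^*$, there is a cube $B$ centered at $0$ such that the Thom class of $(B,\partial B)$ vanishes on $(p^{-1}B,p^{-1}\partial B)$. Choose continuous functions $O_1,O_2,\dots:L^2_{\rm loc}(Z,X)\to[0,1]$ separating points. They embed $p^{-1}B$ in $B\times[0,1]^\N$. By continuity again, there are $l\ge1$ and a compact polyhedron
\[
N\subset W:=B\times[0,1]^l,
\]
a neighborhood of the image of $p^{-1}B$, such that the Thom class vanishes on $(N,\partial N)$. Here and below, $\partial$ denotes the part lying over the boundary of the cube of parameters.

By Lemma~\ref{lem:compact} there is $\varepsilon>0$ such that $(e,O_1(w),\dots,O_l(w))\in N$ for every $\nu_e$-strip with $e\in B$ and $\cA(w)\le\varepsilon$. All strips with $e\in B$ have area at least some constant $-C$, with $C>0$. So among $k$ such strips of total area $\le0$, at least
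\[
j(k)=\lceil k\varepsilon/(C+\varepsilon)\rceil
\]
have area at most $\varepsilon$. Let $W_j\subset W^k$ consist of the tuples with at least $j$ entries in $N$. Regard $E^k$ as a $k$-fold parameter space. We have shown that the part of $\cM_{E^k}$ over $B^k$ maps to $W_{j(k)}$.

The spectra $Y_j=\Sigma^{-dk}(W_j/\partial W_j)$ have dimension at most $lk$, and $Y_0\simeq\Sph$. They form the $k$-th smash power of the two-step filtered spectrum $(A\to\Sph)$, where $A=\Sigma^{-d}(N/\partial N)$. By the choice of $N$, the module map $MU\wedge A\to MU$ is null. So after smashing with $MU$, the two-step object is the sum of the unit $(0\to MU)$ and of $(MU\wedge A\to0)$. Smashing a filtered module with the second summand replaces it by its shifted associated graded, smashed with $A$, and this has null transition maps. It follows that $Y_j\to Y_{j-1}$ is $MU$-null for every $j\ge1$. By Theorem~\ref{thm:HS}, $Y_{j(k)}\to\Sph$ is null for large $k$.

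Add to $E^k$ a summand $\R^h$ acting by zero, and call the result $E'$. Put $W'=W_{j(k)}\times[-1,1]^h$. The projection $\partial W'\to E'\setminus\{0\}$ defines a stable cohomotopy class, and we have just shown that its coboundary vanishes. For large $h$ we have $\dim W'<2(\dim E'-1)-1$. By the Freudenthal theorem the projection then extends to a map $\sigma:W'\to E'\setminus\{0\}$. Put $\Phi=e-\sigma$ over $B^k\times[-1,1]^h$ and $\Phi=0$ elsewhere. This is a feedback on $\cM_{E'}$.
\end{proof}

\subsection{From a feedback to a displacement}

In this subsection we assume $(F_1)$. We first encode the feedback in a differential equation on path space.

Give $E$ a Euclidean norm and let $R_0=\sup|\Phi|+1$. The functions
\[
O_f(e,w)=\int_Zf(s,t,w,e)\,ds\,dt,\qquad f\in C_c^\infty(Z\times X\times E),
\]
separate the points of the compact set $\cM_E\cap\{|e|\le R_0\}$. By the Stone--Weierstrass theorem we may assume that $\Phi=\phi\circ O_f$, where $f$ now takes values in $\R^l$ and $\phi:\R^l\to E$ is smooth with $|\phi|\le R_0$.

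Let $f$ and all the $\nu_e$ be supported in $|s|<s_0$. Choose $\beta\in C_c^\infty((s_0,s_0+1))$ with integral $1$, and a bounded smooth map $\chi:E\to E$ equal to the identity on $|e|\le R_0$. Let $\cP$ be the space of $W^{1,2}$ paths $\gamma:[0,1]\to X$ with both ends in $K$, with the uniform topology. For $R>s_0+1$ put
\[
Q=(\R/2R\Z)\times E\times\R^l,\qquad q=(\tau,x,y),\quad\tau\in[-R,R].
\]
On $\cP\times Q$ consider the formal vector field $V=(\delta,\,1,\,x+b_1,\,-y+b_2)$, where
\begin{align*}
\delta&=-J\dot\gamma+\nu_{\chi(\exp(-\tau)x)}(\tau,t,\gamma),\\
b_1&=-\exp(\tau)\,\beta(\tau)\,\phi(\exp(\tau)y),\qquad
b_2=\exp(-\tau)\int_0^1f(\tau,t,\gamma,\exp(-\tau)x)\,dt .
\end{align*}
Both $|b_1|$ and $|b_2|$ are bounded by a constant $b$ independent of $R$. A \emph{trajectory} is a curve $s\mapsto(w(s,\cdot),q(s))$ with velocity $V$, where $w$ is of class $W^{1,2}$ with boundary values in $K$ and $q$ is absolutely continuous. A \emph{period} is a trajectory along which $\tau$ runs once from $-R$ to $R$. The area of a trajectory is the integral along it of
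\[
c(\gamma,q)=\int_0^1\omega(\delta,\dot\gamma)\,dt .
\]

\begin{lemma}\label{lem:period}
For large $R$, every period along which $|x|,|y|\le b$ has positive area.
\end{lemma}

\begin{proof}
Parametrize the period by $s=\tau$, and put $e(s)=\exp(-s)x(s)$ and $o(s)=\exp(s)y(s)$. Then
\[
e'=-\beta(s)\phi(o),\qquad o'=\int_0^1f(s,t,w,e)\,dt .
\]
So $e$ equals a constant $e_0$ for $s\le s_0$, and $o$ is constant for $s\ge s_0$. Thus $w$ is a $\nu_{\chi(e_0)}$-strip on $[-R,R]$, and
\[
e_0=e(R)+\phi\big(o(-R)+O_f(e_0,w)\big),\qquad |e(R)|,\,|o(-R)|\le b\exp(-R).
\]
If such periods of area $\le0$ existed for $R\to\infty$, Lemma~\ref{lem:compact} would give a limit with $e_0=\phi(O_f(e_0,w))$. Then $|e_0|\le R_0$, so $\chi(e_0)=e_0$ and $(e_0,w)\in\cM_E$. This contradicts the definition of a feedback.
\end{proof}

Fix such an $R$. Choose a $C^1$-dense sequence $H_1,H_2,\dots$ in $C_c^\infty((0,1)\times X)$, and put
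\[
\eta_i(\gamma)=\int_0^1H_i(t,\gamma)\,dt,\qquad V\eta_i=\int_0^1d_XH_i(\delta)\,dt .
\]
For a smooth function $g$ of $q$ and finitely many $\eta_i$, define the function $Vg$ on $\cP\times Q$ by the chain rule. We call $g$ a \emph{test function} if it has compact support in these variables.

\begin{lemma}\label{lem:lyapunov}
There is a test function $g_0$ such that $g=|x|^2-|y|^2+g_0$ satisfies $c+Vg>0$ on $\cP\times Q$.
\end{lemma}

\begin{proof}
Put $\tilde c=c+V(|x|^2-|y|^2)$. Since $\omega(-J\dot\gamma,\dot\gamma)=|\dot\gamma|^2$, we have
\[
\tilde c\ge\tfrac12\|\dot\gamma\|_{L^2}^2+|x|^2+|y|^2-\text{const}.
\]
On $W^{1,2}$-bounded sets, uniform convergence implies weak convergence of $\dot\gamma$. So the sublevel sets of $\tilde c$ are compact. For a test function $h$, the function $Vh$ is affine in $\dot\gamma$. It is therefore continuous on these sublevel sets, and $|Vh|\le C_h(1+\|\dot\gamma\|_{L^2})$. Suppose that the lemma is false.

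\emph{Step 1: an invariant measure.} Take test functions $h_1,\dots,h_k$ and $\varepsilon\in(0,1)$. We claim that the convex hull of the image of $(\tilde c,Vh_1,\dots,Vh_k)$ meets $(-\infty,\varepsilon)\times(-\varepsilon,\varepsilon)^k$. Otherwise a separating hyperplane gives numbers $\kappa_0\ge0,\kappa_1,\dots,\kappa_k$ such that $\kappa_0\tilde c+V(\sum\kappa_ih_i)$ has a positive lower bound. Then a positive multiple of $\sum\kappa_ih_i$ serves as $g_0$; when $\kappa_0=0$ we use that $\tilde c$ is bounded below. This proves the claim.

The probability measures with $\int\tilde c\,d\mu\le1$ form a compact set, by Prokhorov's theorem. On this set $\int\tilde c\,d\mu$ is lower semicontinuous. Each $\int Vh\,d\mu$ is continuous, because $Vh$ is continuous on the sublevel sets and grows at most like the square root of $\tilde c$. By the claim and the finite intersection property, there is a probability measure $\mu$ on $\cP\times Q$ with
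\[
\int\tilde c\,d\mu\le0,\qquad\int Vh\,d\mu=0\quad\text{for all test functions }h .
\]

\emph{Step 2: random trajectories.} An embedding of $Q$ in a Euclidean space, together with the $\eta_i$, maps the $\sigma$-compact space $\cP\times Q$ continuously and injectively into $\R^\N$. Theorem~\ref{thm:AT} gives a random integral curve on $[0,4R]$ whose law at each time is $\mu$. By Fubini's theorem, almost surely it is a point $(\gamma_s,q(s))$ of $\cP\times Q$ for almost every $s$, and $\int\|\dot\gamma_s\|^2_{L^2}\,ds<\infty$.

Put $w(s,t)=\gamma_s(t)$. By density, the equation $\frac d{ds}\int H(t,w)\,dt=\int d_XH(\delta)\,dt$ holds in distributions for every $H\in C_c^\infty((0,1)\times X)$. Take for $H$ a function of $t$ times a Euclidean coordinate of $X$. This shows that $\partial_sw=\delta$ in distributions. As $\delta\in L^2$, the curve is almost surely a trajectory.

Along a trajectory,
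\[
(|x(s)|-b)_+\ge\exp(s)\,(|x(0)|-b)_+,\qquad(|y(s)|-b)_+\le\exp(-s)\,(|y(0)|-b)_+ .
\]
The expectations of the left sides are finite and independent of $s$, so they vanish. Hence $|x|,|y|\le b$ almost surely. Near the support of $\mu$ the function $|x|^2-|y|^2$ thus agrees with a test function, and we get $\int c\,d\mu=\int\tilde c\,d\mu\le0$.

\emph{Step 3: the mean area.} Let $\sigma(\tau)\in[0,2R)$ represent $\tau+R$. The times $s\in[0,4R]$ with $s-\sigma(\tau(s))\in[0,2R)$ make up exactly one period. For fixed $\tau$, the set of $s\in[0,4R]$ with $s-\sigma(\tau)\in[0,2R)$ has length $2R$. By Fubini's theorem the expected area of this period is $2R\int c\,d\mu\le0$. This contradicts Lemma~\ref{lem:period}.
\end{proof}

\begin{lemma}\label{lem:F-to-disp}
Condition $(F_1)$ implies that $K$ is stably displaceable.
\end{lemma}

\begin{proof}
Let $g_0$ depend on $\tau$ and $\vartheta=(\eta_1,\dots,\eta_k,x,y)\in\R^D$. Denote the momenta conjugate to $\eta_i,x,y,\tau$ by $p_i,p_x,p_y,p_\tau$. Choose $S$ so large that the cube $(-S/2,S/2)^D$ contains the $\vartheta$-support of $g_0$ and all vectors $(\eta(\gamma),p_x/2,-p_y/2)$ with $\gamma\in\cP$ and $|p_x|,|p_y|\le\max|dg_0|$. Extend $g_0$ from this cube to an $S\Z^D$-periodic function, and regard it as a function on the torus
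\[
\mathbb T=(\R/2S\Z)^D\times\R/2R\Z .
\]
Let $\psi=\sum_i\cos(\pi\vartheta_i/S)$. Its critical points are those with $\vartheta\in S\Z^D$.

On $X\times T^*\mathbb T$ let $\varphi$ be the time-one map of the Hamiltonian
\[
\sum_ip_iH_i(t,\cdot)+\tfrac14\big(|p_x|^2-|p_y|^2\big).
\]
It preserves $\tau$ and all momenta. It moves the $X$-coordinate along a solution $\gamma$ of $\dot\gamma=\sum p_iX_{H_i}$, and it adds $(\eta(\gamma),p_x/2,-p_y/2)$ to $\vartheta$. We claim that for large $C$,
\begin{equation}\label{eq:disjoint}
\varphi\big(K\times\operatorname{graph}(C\,d\psi)\big)\cap\big(K\times\operatorname{graph}(-dg_0)\big)=\emptyset .
\end{equation}

At an intersection point the momenta are bounded by $\max|dg_0|$, so $d\psi=O(1/C)$ at the initial point. Suppose that intersection points exist for $C\to\infty$. In a limit the initial value of $\vartheta$ lies in $S\Z^D$, and by periodicity we may take it to be $0$. The final point then has $\eta=\eta(\gamma)$ with $\gamma\in\cP$, and $p_x=2x$, $p_y=-2y$, $p_\tau=0$. Since it lies on the graph of $-dg_0$, at $(\eta(\gamma),q)$ we have
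\[
\partial_qg=0,\qquad\partial_{\eta_i}g=-p_i .
\]
Hence $Vg=-\sum p_iV\eta_i$. On the other hand $c=\int\omega(\delta,\sum p_iX_{H_i})\,dt=\sum p_iV\eta_i$. So $c+Vg=0$, contradicting Lemma~\ref{lem:lyapunov}. This proves \eqref{eq:disjoint}.

Both graphs are Hamiltonian isotopic to the zero section. So a Hamiltonian isotopy displaces $K\times\mathbb T$, and it can be cut off outside the compact set swept out by $K\times\mathbb T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Clearly (1) implies (3). Lemma~\ref{lem:disp-to-F} gives $(3)\Rightarrow(4)$, and Lemmas~\ref{lem:Fk-F1} and~\ref{lem:F-to-disp} give $(4)\Rightarrow(1)$. Lemmas~\ref{lem:Fk-F1} and~\ref{lem:nilp} give $(4)\Leftrightarrow(2)$.
\end{proof}

\section{Proof of Theorem~\ref{B}}\label{sec:B}

We now apply Theorem~\ref{A} to toric fibers, with the notation of Section~\ref{sec:formal}.

\begin{theorem}[Theorem~\ref{B}]\label{thm:B}
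If $L(\bu)$ is formally balanced, then all its stabilizations are stably non-displaceable. Otherwise $L(\bu)^{[r]}$ is stably displaceable for all large $r$, and some stabilization of $L(\bu)$ is displaceable.
\end{theorem}

We work on the disc, with coordinate $\zeta$. Let $\cB_b^{[r]}$ be the space of tuples $(B_{j,i})$ of finite Blaschke products, $1\le j\le m$ and $1\le i\le r$, with $\sum a_j\deg B_{j,i}\le b$. Unimodular constants count as products of degree $0$. We use the topology of locally uniform convergence in the open disc. The space is compact, since a zero which escapes to the boundary only lowers the degree. The torus $G$ acts freely on it. We write $\cB_b$ for $\cB_b^{[1]}$.

For $\alpha\in\Z_{\ge0}^m$ let
\[
V_\alpha=\bigoplus_{j=1}^m\operatorname{span}_\C(\zeta^{-1},\dots,\zeta^{-\alpha_j}),
\]
where $G$ acts on the $j$-th summand by the $j$-th character. Over the quotient of a compact free $G$-space, the associated bundle has Euler class $z^\alpha$.

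\subsection{Displacement}

\begin{proposition}\label{prop:flex}
If \eqref{eq:cert} holds and $(r-1)\min a_j>a\cdot\alpha$, then $L(\bu)^{[r]}$ is stably displaceable.
\end{proposition}

\begin{proof}
We use the toric complex structure. The commuting vector fields $N_{j,i}=\xi_{j,i}\,\partial/\partial\xi_{j,1}$, $2\le i\le r$, have flows which preserve $U$ and commute with $G_\C$. So they descend to $X^{[r]}$. Let $E$ be the space of tuples $A=(A_{j,i})_{i\ge2}$ with $A_{j,i}\in\operatorname{span}_\C(\zeta^{-1},\dots,\zeta^{-\alpha_j})$. Fix $\chi\in C_c^\infty(\D)$ equal to $1$ near $0$, and consider
\begin{equation}\label{eq:toricCR}
\partial_{\bar\zeta}w=-(\partial_{\bar\zeta}\chi)\sum_{j,\ i\ge2}A_{j,i}(\zeta)\,N_{j,i}(w).
\end{equation}
We determine $\cM_E$ by adapting the classification of discs in \cite{CO}.

Let $\Gamma(\zeta)$, $\zeta\ne0$, be the automorphism which adds $\chi\sum_iA_{j,i}\xi_{j,i}$ to each $\xi_{j,1}$. Equation \eqref{eq:toricCR} says that $w$ is holomorphic near $0$ and $\Gamma w$ is holomorphic away from $0$. Holomorphic maps of class $W^{1,2}$ with Lagrangian boundary conditions are smooth up to the boundary \cite[Section 2]{Ye}, so $w$ is smooth.

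Locally $w$ lifts to solutions of the same equation in $U$, and two such lifts differ by a holomorphic map to $G_\C$. The resulting holomorphic $G_\C$-bundle over the disc is trivial, so there is a global lift $\xi$. By solving a Dirichlet problem we arrange that $\xi(\partial\D)\subset T(a)^r$. Then $\xi$ is unique up to $G$, and there are finite Blaschke products with
\begin{equation}\label{eq:lift}
\xi_{j,i}=\sqrt{a_j/\pi}\,B_{j,i}\quad(i\ge2),\qquad
\xi_{j,1}=\sqrt{a_j/\pi}\,\Big(\zeta^{-\alpha_j}B_{j,1}-\chi\sum_{i\ge2}A_{j,i}B_{j,i}\Big).
\end{equation}
The area of $w$ is that of $\xi$, and it is determined by the boundary winding numbers. It equals $\sum a_j\deg B_{j,i}-a\cdot\alpha$. So $\cA(w)\le0$ means that $B\in\cB:=\cB^{[r]}_{a\cdot\alpha}$.

Let $s(B)\in V_\alpha$ be the tuple of polar parts of $\zeta^{-\alpha_j}B_{j,1}$, and let $\pi_B(A)\in V_\alpha$ be the tuple of polar parts of $\sum_iA_{j,i}B_{j,i}$. Smoothness of $\xi$ at $0$ means that $\pi_B(A)=s(B)$.

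By the choice of $r$, for every $B\in\cB$ and every $j$, one of $B_{j,2},\dots,B_{j,r}$ is a nonzero constant. This has two consequences. First, $\pi_B:E\to V_\alpha$ is surjective. Second, whenever $\pi_B(A)=s(B)$, formula \eqref{eq:lift} defines a map into $U$, and hence a solution. Therefore
\[
\cM_E\cong\{(A,B)\in E\times\cB:\pi_B(A)=s(B)\}/G .
\]
The bijection from right to left is continuous. It is a homeomorphism because both sides are proper over $E$.

So $\cM_E$ is an affine bundle over $\cB/G$, modelled on $\ker\pi$. After choosing a section, $p$ is properly homotopic to the natural map $\ker\pi\to E$. The trivial bundle with fiber $E$ is the sum of $\ker\pi$ and the bundle associated with $V_\alpha$. Hence $\theta_E$ is, up to sign, the Thom class of $\ker\pi$ times $z^\alpha\in MU^*(\cB/G)$.

Let $a\cdot\beta>a\cdot\alpha$. For each $B\in\cB$ there is a $j$ with $\deg B_{j,1}<\beta_j$. So the Taylor coefficients at $0$ of order less than $\beta_j$ of the $B_{j,1}$ form a nowhere vanishing section of a bundle with Euler class $z^\beta$. Thus $z^\beta=0$ on $\cB/G$, and \eqref{eq:cert} gives $z^\alpha=0$ there. So $\theta_E=0$, and Theorem~\ref{A} applies.
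\end{proof}

\subsection{Non-displacement}

Let $Y_b\subset(S^\infty)^m$ be the union of the products $\prod_jS^{2\gamma_j+1}$ with $a\cdot\gamma\le b$.

\begin{lemma}\label{lem:upstairs}
If $L(\bu)$ is stably displaceable, then for every $C>0$ there is $\alpha$ such that $z^\alpha=0$ in $MU^*(Y_{a\cdot\alpha+C}/G)$.
\end{lemma}

\begin{proof}
A displacing Hamiltonian lifts to a $G$-invariant compactly supported Hamiltonian on $\C^m\times T^*T^d$ which displaces $T(a)\times T^d$. Lemma~\ref{lem:gromov} gives a bounded continuous $G$-equivariant $\nu$ such that
\begin{equation}\label{eq:upstairs}
\partial_{\bar\zeta}w=\nu(\zeta,w),\qquad w:(\D,\partial\D)\to(\C^m\times\C^d,\,T(a)\times\R^d),
\end{equation}
has no solution of area at most $C$.

Let $E_k\subset L^2(\D,\C^m\oplus\C^d)$ consist of the polynomials in $\zeta,\bar\zeta$ of degree less than $k$, and let $\Pi_k$ be the orthogonal projection onto it. Put $\alpha=(k,\dots,k)$ and $b=a\cdot\alpha+C$. For $e=(e',e'')\in E_k$, let $\hat e(\zeta,\bar\zeta)$ be the polynomial divisible by $\bar\zeta$ with $\partial_{\bar\zeta}\hat e=e'$. For $B\in\cB_b$ write
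\[
\big(\sqrt{a_j/\pi}\,\zeta^{-k}B_j\big)_j-\hat e(\zeta,\zeta^{-1})=h_-+h_+,
\]
with $h_-\in V_\alpha$ and $h_+$ holomorphic. Put $w=(\hat e+h_+,\mathsf Se'')$, so that $\partial_{\bar\zeta}w=e$. We obtain a continuous $G$-map
\[
\Theta:\cB_b\times E_k\to V_\alpha\oplus E_k,\qquad\Theta(B,e)=\big(h_-,\ e-\Pi_k\nu(w)\big).
\]

At a zero of $\Theta$, the map $w$ satisfies the boundary condition of \eqref{eq:upstairs}, has area $\sum a_j(\deg B_j-k)\le C$, and solves $\partial_{\bar\zeta}w=\Pi_k\nu(w)$. Suppose that zeros exist for arbitrarily large $k$. By \eqref{eq:energy} these maps are bounded in $W^{1,2}$. Along a weakly convergent subsequence $\Pi_k\nu(w)$ converges strongly in $L^2$. As in Lemma~\ref{lem:compact}, the limit solves \eqref{eq:upstairs} and has area at most $C$. This is impossible, so $\Theta$ has no zero for large $k$.

The zeros of the homotopy $(sh_-,\,e-s\Pi_k\nu(w))$, $s\in[0,1]$, stay in a compact set. So the compactly supported Euler class of the section $(0,e)$ over $(\cB_b\times E_k)/G$ vanishes. This class is $z^\alpha$ times the Thom class of $E_k$. Hence $z^\alpha=0$ on $\cB_b/G$.

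It remains to map $Y_b$ equivariantly to $\cB_b$, which the Schur algorithm does. For a unit vector $c=(c_0,\dots,c_i)$ put $B_c=c_0$ if $|c_0|=1$, and otherwise
\[
B_c=\frac{c_0+\zeta B_{c'}}{1+\bar c_0\zeta B_{c'}},\qquad c'=\frac{(c_1,\dots,c_i)}{\sqrt{1-|c_0|^2}} .
\]
This is a Blaschke product of degree at most $i$. It depends continuously and $S^1$-equivariantly on $c$, and is unchanged when a zero is appended to $c$.
\end{proof}

Write $MU^*=\Z[x_1,x_2,\dots]$ with $x_i$ of degree $-2i$. Fix $H$, and let $h$ be the $MU$-module $MU/(x_{H+1},x_{H+2},\dots)$. Its coefficient ring $h^*=\Z[x_1,\dots,x_H]$ is Noetherian. Let $\cR=h^*[[z_1,\dots,z_m]]$, in the graded sense, and let $I_b$ be the ideal generated by the $z^\beta$ with $a\cdot\beta>b$.

\begin{lemma}\label{lem:lag}
There is $C>0$ such that, for all $b$, every element of $\cR$ which vanishes in $h^*(Y_{b+C}/G)$ lies in $I_b+(\rho_1,\dots,\rho_n)$.
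\end{lemma}

\begin{proof}
Let $\mathfrak j_i=(\rho_1,\dots,\rho_i)$ and $\cR_i=\cR/\mathfrak j_i$. Call an inverse system indexed by $b$ \emph{negligible} if for some $C$ all its maps from level $b+C$ to level $b$ vanish. Negligible systems are closed under subobjects, quotients and extensions.

We first show that the kernel of $\rho_i$ on $\cR_{i-1}/I_b$ is negligible. Give $z_j$ the weight $a_j$. The associated graded ring $h^*[z]$ is Noetherian, so the initial forms of finitely many elements of $\mathfrak j_i$ generate its initial ideal. Let their weights be at most $C_0$. The set of weights is discrete and $\cR$ is complete, so successive approximation gives $\mathfrak j_i\cap I_{b+C_0}\subset I_b\,\mathfrak j_i$. Thus if $\rho_if\in I_{b+C_0}\cR_{i-1}$, then $\rho_if=\rho_if'$ in $\cR_{i-1}$ for some $f'\in I_b$. Since $\rho_i$ is not a zero divisor in $\cR_{i-1}$, we get $f\in I_b\cR_{i-1}$.

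Let $G_i\subset T^m$ be the common kernel of the first $i$ basis elements of $M$, so that $G_0=T^m$ and $G_n=G$. Put $A_i=h^*(Y_b/G_i)$. We claim that $\cR_i/I_b\to A_i$ has negligible kernel and cokernel. For $i=0$ it is an isomorphism, because $Y_b/T^m$ is the subcomplex of $(\C P^\infty)^m$ formed by the cells $\gamma$ with $a\cdot\gamma\le b$. The circle bundle $Y_b/G_i\to Y_b/G_{i-1}$ has Euler class $\rho_i$, and its Gysin sequence gives
\[
0\to\operatorname{coker}(\rho_i|A_{i-1})\to A_i\to\ker(\rho_i|A_{i-1})\to0 .
\]
By induction and the previous paragraph, the last term is negligible. Also by induction, the map from $\cR_i/I_b$ to the first term has negligible kernel and cokernel. This proves the claim, and the case $i=n$ is the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that $L(\bu)$ is not formally balanced. By Lemma~\ref{lem:certificate} and Proposition~\ref{prop:flex}, $L(\bu)^{[r]}$ is stably displaceable for all large $r$. The displacing Hamiltonian is supported over a bounded part of $T^*T^d$. Embedding this part in a product of large spheres gives a displaceable stabilization.

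Suppose now that $L(\bu)$ is formally balanced. By Lemma~\ref{lem:stab} it suffices to show that every formally balanced fiber is stably non-displaceable, so we consider $L(\bu)$ itself. View a solution as a homomorphism on the free group $\Z^m/M$, and keep its values on a basis. By Quillen's theorem $F$ is classified by a map on $MU^*$. Change this map by sending $x_i$ to $0$ for $i>H$. This alters $F$ only in degrees above $H+1$, so for large $H$ the new $z_j$ still have valuation $a_j$. We obtain a ring homomorphism from $\cR$ to the valuation ring of $\Bbbk$ which kills the $\rho_i$ and satisfies $\val(z_j)=a_j$.

Take $C$ from Lemma~\ref{lem:lag}. If $L(\bu)$ were stably displaceable, Lemmas~\ref{lem:upstairs} and~\ref{lem:lag} would give $\alpha$ with $z^\alpha\in I_{a\cdot\alpha}+(\rho_1,\dots,\rho_n)$. The image of $z^\alpha$ has valuation $a\cdot\alpha$, whereas every element of this ideal has an image of larger valuation. This contradiction completes the proof.
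\end{proof}

\end{document}
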